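\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\tow}{tow}

\title{Uniquely Colourable Graphs Are Not Abundant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph $H$ is $K_t$-abundant if its density in graphs that are $\eps$-far from $K_t$-free is always at least polynomial in $\eps$. Gir\~ao, Hurley, Illingworth, and Michel constructed many abundant graphs and called for a new method of ruling out abundance. We give a method whose only hypothesis is that any two colour classes of $H$ induce a connected graph. It shows that, for $t\ge4$, no uniquely $t$-colourable graph is $K_t$-abundant. For $t\ge7$ we determine the extent of the failure: for \emph{every} uniquely $t$-colourable graph, the reciprocal of the least possible density is a tower of twos of height $\Theta(\log(1/\eps))$. Such graphs can have arbitrarily large girth while being homomorphic to any prescribed graph that is not $t$-colourable. The case $t=3$ remains open.
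\end{abstract}

\maketitle

\section{Introduction}

The graph removal lemma of Ruzsa and Szemer\'edi~\cite{RS} and Erd\H{o}s, Frankl, and R\"odl~\cite{EFR} draws a local conclusion from a global hypothesis. Its \emph{asymmetric} form concerns two graphs $F$ and $H$, with $H$ homomorphic to $F$, and says:
\begin{quote}
If at least $\eps n^2$ edges must be deleted from a large $n$-vertex graph to make it $F$-free, then it contains $\delta n^{\abs H}$ copies of $H$, where $\delta>0$ does not depend on $n$.
\end{quote}
Fox~\cite{Fox} showed that $1/\delta$ can always be taken to be a tower of twos of height $\cO(\log(1/\eps))$. When $H=F$, the dependence is polynomial only for bipartite graphs, by a theorem of Alon~\cite{Alon}. For $H\ne F$ it can be polynomial in many other cases, as was discovered by Gishboliner, Shapira, and Wigderson~\cite{GSW} and by Gir\~ao, Hurley, Illingworth, and Michel~\cite{GHIM}. This leads to the question:
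\begin{quote}
Which features of $H$ decide how $\delta$ depends on $\eps$?
\end{quote}
We show that a simple connectivity property of the colourings of $H$ is enough to force bad behaviour. There are two parts to this:
\begin{itemize}
\item With four or more colours, the property rules out a polynomial dependence.
\item With seven or more colours, it makes Fox's tower necessary.
\end{itemize}
We introduce the two parts in turn. The first is proved in Section~\ref{sec:linked} and the second in Sections~\ref{sec:conditions}--\ref{sec:tower}.

\subsection*{Notation}
Logarithms are natural unless a base is shown. We write $H\to F$ if there is a homomorphism from $H$ to $F$. Let $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$, with non-integer arguments rounded down. An $n$-vertex graph is \defn{$\eps$-far from $F$-free} if it satisfies the hypothesis quoted above. Let $\delta_{F,H}(\eps)$ be the limit inferior, as $n\to\infty$, of the least value of $\hom(H,G)/n^{\abs H}$ over such graphs $G$. For vectors, $\abs{x}$ is the Euclidean norm.

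\subsection{Graphs that are not abundant}

A graph $H$ is \defn{$F$-abundant} if $\delta_{F,H}(\eps)\ge\eps^{C}$ for some $C$ and all small $\eps$. Gir\~ao, Hurley, Illingworth, and Michel built abundant graphs by glueing operations, and found $K_t$-abundant graphs of chromatic number $t$ and arbitrarily large girth. Sun, Wang, Yang, and Zeng~\cite{SWYZ} later confirmed their conjecture that abundance is always witnessed by a single colouring.

The negative results in~\cite{GSW,GHIM} all come from the Ruzsa--Szemer\'edi construction, which takes as input a large set of integers with no non-trivial solution to a linear equation. Behrend's spheres~\cite{Behrend} provide such sets for convex equations. This settles the case where every $t$-colouring of $H$ has a cycle along which the colours increase, and by \cite[Lemma~4.1]{GHIM} convex equations yield nothing further. In particular, they say nothing about graphs of girth greater than $t$. To go further, Gishboliner, Shapira, and Wigderson assumed a positive answer to Ruzsa's open question on equations of genus one~\cite{Ruzsa}, and applied it to a pseudorandom graph $H$. It is suggested in \cite[Section~5]{GHIM} that if convex equations are the only ones that can be avoided, then increasing cycles might be the only obstruction to abundance.

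Our first result needs no hypothesis on equations and no pseudorandomness. A graph is \defn{uniquely $t$-colourable} if it has chromatic number $t$ and only one partition into $t$ independent sets.

\begin{theorem}\label{thm:notabundant}
Let $t\ge4$. No uniquely $t$-colourable graph $H$ is $K_t$-abundant. More precisely, there is $c=c(t)>0$ such that $\delta_{K_t,H}(\eps)\le\exp(-c\log^{3/2}(1/\eps))$ for all small $\eps$.
\end{theorem}

\subsection{Tower-type bounds}

Behrend's sets give only quasi-polynomial bounds, so one might still hope that sparse graphs $H$ have reasonable asymmetric removal lemmas. Our main theorem shows that, with seven or more colours, \emph{no} uniquely colourable graph does.

\begin{theorem}\label{thm:tower}
Let $t\ge7$ and let $H$ be uniquely $t$-colourable. There are $c,C>0$ such that, for all small $\eps$,
\[
\tow\bigl(c\log(1/\eps)\bigr)\le\frac1{\delta_{K_t,H}(\eps)}\le\tow\bigl(C\log(1/\eps)\bigr).
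\]
\end{theorem}

The upper bound is Fox's. The theorem covers $H=K_t$, but its point is that $H$ may be very sparse and need not be an expander. The next corollary makes this precise. It is a counterpart to \cite[Theorem~1.1]{GHIM}, by which a $K_t$-abundant graph can fail to map to any given $G$ with $K_t\nrightarrow G$.

\begin{corollary}\label{cor:girth}
Let $t\ge4$, let $\ell$ be a positive integer, and let $G$ be a graph with $G\nrightarrow K_t$. There is a graph $H\to G$ of chromatic number $t$ and girth greater than $\ell$ that is not $K_t$-abundant. If $t\ge7$, then $H$ satisfies the bounds of Theorem~\ref{thm:tower}.
\end{corollary}

Taking $G$ to be a Kneser graph, for instance, makes the fractional chromatic number of $H$ arbitrarily close to $2$.

\subsection{The method}

Suppose that in a copy of $H$ all vertices of one colour are known to carry the same vector $y$. Behrend's argument can then force $x+w+y=0$ along every edge between two other colours, where $x$ and $w$ are carried by the ends of the edge. If those two colours induce a connected graph, then $x$ is also constant on its colour class. With at least four colours this starts a chain reaction, which proves Theorem~\ref{thm:notabundant}. For Theorem~\ref{thm:tower} we use the information that has already been forced to make each step of the chain almost free. A constant factor in $\eps$ then buys a whole exponential.

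Several ingredients have their origins elsewhere. Lemma~\ref{lem:zerosum} combines Behrend's argument with the idea, due to Alon, Moitra, and Sudakov~\cite{AMS}, that a nearly complete graph can hide rigid structure on small subsets. Lemma~\ref{lem:circuit} uses Shamir's secret sharing~\cite{Shamir} and the multiplication of shares from Ben-Or, Goldwasser, and Wigderson~\cite{BGW}. The decomposition in Lemma~\ref{lem:estimate} is a discrete relative of the fact that dependent Cauchy variables can sum to a non-zero constant~\cite{PRWW}. The pairs of lists in Lemma~\ref{lem:lookup} are reminiscent of private information retrieval~\cite{CGKS}.

\section{Linked colourings}\label{sec:linked}

We first isolate the property of $H$ that is used, and reduce our theorems to statements about coloured graphs. We then give the construction for four colours.

\begin{definition}
A properly $t$-coloured graph with colour classes $V_1,\dots,V_t$ is \defn{linked} if every class is non-empty and $V_u\cup V_v$ induces a connected graph for all $u\ne v$.
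\end{definition}

A linked graph is connected, and each of its vertices has a neighbour of every other colour. It is well known that every $t$-colouring of a uniquely $t$-colourable graph is linked: otherwise, swapping $u$ and $v$ on one component of $V_u\cup V_v$ would give a different partition.

\begin{definition}
A measure on a product $W_1\times\dots\times W_t$ of finite sets is \defn{flat} if, for all $u\ne v$, its marginal on $W_u\times W_v$ is pointwise at most the uniform probability measure. A $t$-partite graph with parts $W_1,\dots,W_t$ has \defn{weight $p$} if some flat measure of total mass at least $p$ is supported on its copies of $K_t$.
\end{definition}

The \defn{density} of a $t$-coloured graph in such a graph is the proportion of homomorphisms among the maps that send each $V_v$ into $W_v$. We will prove the following two results.

\begin{theorem}\label{thm:four}
For every positive even $m$ there is a $4$-partite graph of weight $e^{-\cO(m^2)}$ in which every linked $4$-coloured graph has density at most $2^{-m^3/2}$.
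\end{theorem}

\begin{theorem}\label{thm:seven}
For every $h\ge7$ there is $C$ such that the following holds. For every $j\ge1$ there is a $7$-partite graph of weight $e^{-Cj}$ in which every linked $7$-coloured graph on at most $h$ vertices has density at most $1/\tow(j)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:notabundant} and~\ref{thm:tower}]
Take the $r$-partite graph given by one of these theorems, where $r\in\{4,7\}$ and $h=\abs H$. Let $p$ be its weight and $\delta$ the bound on the densities. Add $t-r$ single-vertex parts joined to everything else. Then blow up the vertices of each part evenly, so that every part has $n/t$ vertices.

Spreading the flat measure evenly over the blow-up gives a flat measure of mass at least $p$ on copies of $K_t$. The copies through any one edge have total mass at most $(t/n)^2$, so the blow-up is $(p/t^2)$-far from $K_t$-free. A homomorphism from $H$ to the blow-up induces one of the $t!$ colourings of $H$, and the first $r$ classes of this colouring form a linked graph. Hence there are at most $t!\,\delta(n/t)^{\abs H}\le\delta n^{\abs H}$ homomorphisms. Choosing $m$ or $j$ as large as possible subject to $p/t^2\ge\eps$ gives the required upper bounds on $\delta_{K_t,H}(\eps)$.

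For the other direction, \cite[Theorem~1]{Fox} gives $1/\delta_{K_t,K_t}(\eps)\le\tow(\cO(\log(1/\eps)))$. Since $H$ is a subgraph of a blow-up of $K_t$, its density in any large graph is at least polynomial in that of $K_t$; see the proof of \cite[Lemma~2.3]{GHIM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:girth}]
Let $B$ be a component of $G$ with $\chi(B)>t$. Greenwell and Lov\'asz~\cite{GL} proved that for every connected $B$ with $\chi(B)>t$, the categorical product $H_0=B\times K_t$ is uniquely $t$-colourable. In particular, no two $t$-colourings of $H_0$ differ at exactly one vertex. For any $H_0$ with this last property, a theorem of Ne\v{s}et\v{r}il and Zhu \cite[Theorem~1.1]{NZ} gives a graph $H$ of girth greater than $\ell$ and a surjective homomorphism $H\to H_0$ through which every $t$-colouring of $H$ factors. Thus $H$ is uniquely $t$-colourable and $H\to G$. Now apply Theorems~\ref{thm:notabundant} and~\ref{thm:tower}.
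\end{proof}

\subsection{A chain reaction with four colours}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $B$ be the set of integer points in $[-2^{m+1},2^{m+1}]^m$, and let all four parts be copies of $B^{m/2}$. Given integer points $y_1,\dots,y_m\in[-2^m,2^m]^m$, put $y_0=0$ and $w_j=-y_{j-1}-y_j\in B$. This sequence defines one vertex in each part, namely
\[
(y_j)_{j\text{ odd}}\in W_1,\quad (w_j)_{j\text{ odd}}\in W_2,\quad (y_j)_{j\text{ even}}\in W_3,\quad (w_j)_{j\text{ even}}\in W_4,
\]
where $1\le j\le m$.

There are at least $2^{-m^2}\abs B^m$ sequences, and each of the $2m$ integers $\abs{y_j}^2$ and $\ip{y_{j-1}}{y_j}$ takes $e^{\cO(m)}$ values. So there is a set $\cY$ of at least $e^{-\cO(m^2)}\abs B^m$ sequences on which all these integers are constant. For each $j$, the Gram matrix $\Gamma_j$ of $(y_{j-1},y_j,w_j)$ is then constant on $\cY$, and its entries sum to zero. Our graph is the union of the copies of $K_4$ spanned by the four vertices of each sequence in $\cY$.

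Any two of the four vertices, together with $y_n$ for $n=m$, determine the sequence. Giving each copy mass $\abs B^{-m-1}$ therefore defines a flat measure. Its total mass is $e^{-\cO(m^2)}$, as $\abs B=e^{\cO(m^2)}$.

Now consider a colour-preserving homomorphism from a linked graph. We show by induction on $j$ that $y_j$ and $w_j$ are constant on the colour classes that carry them, and that $y_{j-1}+y_j+w_j=0$. Suppose that $j$ is odd, so that $y_{j-1}$ is either $y_0=0$ or constant on $V_3$. Let $ab$ be an edge with $a\in V_1$ and $b\in V_2$. Both $a$ and $b$ have a neighbour in $V_3$, so the Gram matrix of $(y_{j-1},y_j(a),w_j(b))$ is $\Gamma_j$. The sum of these three vectors therefore has norm zero. Since $V_1\cup V_2$ induces a connected graph, $y_j$ is constant on $V_1$ and $w_j$ is constant on $V_2$. For even $j$, exchange the roles of $(V_1,V_2)$ and $(V_3,V_4)$.

It follows that the image of a vertex of $V_2$ is determined by the images of one vertex of $V_1$ and one of $V_3$. The density is thus at most $\abs B^{-m/2}\le2^{-m^3/2}$.
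\end{proof}

\section{Conditions and reductions}\label{sec:conditions}

The rest of the paper proves Theorem~\ref{thm:seven}, so we fix $h$. The colours are $1,\dots,7$, and we add them modulo $7$. Our plan is to begin with a condition that few maps satisfy, and to replace it step by step with conditions that can be checked along edges. This section sets up the language for doing so.

Let $Z_1,\dots,Z_7$ be finite sets of \defn{data}. A \defn{labelling} is a linked $7$-coloured graph on at most $h$ vertices, together with an element $z_a\in Z_v$ for every colour $v$ and every $a\in V_v$. A labelling of $K_7$ is just a \defn{tuple} in $Z_1\times\dots\times Z_7$. A \defn{condition} is a set of labellings.

\begin{definition}
Let $R$ be a condition for the data $Z_v$, and let $R'$ be a condition for the data $Z_v\times\Omega_v$, where the $\Omega_v$ are finite. We call $R'$ an \defn{extension of $R$ of weight $p$} if, for every tuple $z\in R$, there is a flat measure on $\Omega_1\times\dots\times\Omega_7$ of mass at least $p$ that is supported on $\{\omega:(z,\omega)\in R'\}$. If moreover every labelling in $R'$ becomes a labelling in $R$ when the new variables are forgotten, then $R$ \defn{reduces to $R'$ with weight $p$}.
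\end{definition}

Note that being an extension concerns only tuples, while being a reduction concerns all labellings. We regard old conditions as conditions on new data by ignoring the new variables. The following facts will be used without comment.
\begin{itemize}
\item Extensions compose, as do reductions, and their weights multiply. Indeed, choose the second set of variables conditionally on the first. Since the second measure is flat for every value of the first set, the joint measure is flat.
\item Any superset of an extension is an extension of the same weight.
\item If $R$ extends or reduces to $R'$, then $R\cap S$ does likewise to $R'\cap S$, for any condition $S$.
\end{itemize}

\subsection{Four kinds of condition}

A \defn{local string} at $v$ is a function $Z_v\to\{0,1\}^\ell$. A labelling \defn{fixes} it if it is constant on $V_v$. A \defn{shared string} consists of seven local strings of equal length, one at each colour, and its value is their sum modulo $2$. It is fixed if all seven are. It is \defn{on $uv$} if only the strings at $u$ and $v$ can be non-zero, in which case its value can be computed from the two ends of an edge between $V_u$ and $V_v$.

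\begin{itemize}
\item An \defn{edge condition} is given by sets $E_{uv}\subset Z_u\times Z_v$ for $u<v$. It requires that $(z_a,z_b)\in E_{uv}$ for every edge $ab$ with $a\in V_u$ and $b\in V_v$.
\item A \defn{constancy condition of size $n$} requires that some given local strings, of total length at most $n$, are fixed.
\item A \defn{circuit condition of size $n$} requires in addition that their values are accepted by a given Boolean circuit with at most $n$ gates, each having at most two inputs. Such a circuit can read a shared string using $\cO(1)$ gates per bit.
\item A \defn{look-up condition of size $n$ at $u$} is given by a function $T$ and three shared strings of length at most $n$: a \defn{key} $\kappa_1$ on $u(u+1)$, a key $\kappa_2$ on $u(u+2)$, and a \defn{value} $\xi$. It requires that all three are fixed, that $\kappa_1=\kappa_2$, and that $T(z_a,\kappa_1)=\xi$ for every $a\in V_u$.
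\end{itemize}
Each kind is closed under intersection, provided that look-up conditions are at the same colour. The sizes add, apart from one extra gate for circuits.

\subsection{Adding variables}

The next lemma lets us give a random string to a single edge, or keep it from all edges.

\begin{lemma}\label{lem:variables}
Suppose that for every tuple $z\in R$ we have a measure of mass at least $p$ on the values of some \defn{vertex variables} $\omega_v$, \defn{edge strings} $\eta_{uv}$, and a \defn{secret string} $\zeta$. Suppose that the marginal on $(\omega_u,\omega_v,\eta_{uv})$ is pointwise at most uniform for all $u<v$. Then these measures can be realised by flat measures on new data, in such a way that $\omega_v$ is held by $v$, $\eta_{uv}$ is a shared string on $uv$, and $\zeta$ is a shared string.
\end{lemma}

\begin{proof}
Write each $\eta_{uv}$ as the sum of two uniformly random pieces, and give one to $u$ and one to $v$. Write $\zeta$ as the sum of three uniformly random pieces, and give them to the colours $1$, $2$, and $3$. Between them, two colours $u$ and $v$ receive $\omega_u$, $\omega_v$, both pieces of $\eta_{uv}$, at most one piece of every other edge string, and at most two pieces of $\zeta$. Up to a bijection, this is $(\omega_u,\omega_v,\eta_{uv})$ together with independent uniform bits.
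\end{proof}

There is no restriction on the distribution of the secret. We will usually describe a probability measure with uniform marginals and then restrict it to a likely event. Variables that we do not mention are trivial.

\section{Shrinking conditions}\label{sec:shrink}

In this section we show that constancy and circuit conditions can be made smaller at almost no cost in weight, if we allow edge conditions and short look-ups.

Let $D$ be a large absolute constant, to be chosen in Section~\ref{sec:tower}, and let $k=D^2$. Let $q_1,\dots,q_k$ be the first $k$ primes greater than $7$ and let $M$ be their product, so that $k\le\log M=\cO(k\log k)$. Let $N$ be sufficiently large in terms of $D$ and $h$, and let $s$ be the power of two with
\[
\log^3N\le s<2\log^3N.
\]
In this section $\cO(\cdot)$ hides only absolute constants, and $o(\cdot)$ refers to $N\to\infty$ with $D$ and $h$ fixed.

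An extension or reduction is \defn{cheap} if its weight is $1-o(1/\log N)$. A condition is \defn{routine} if it is the intersection of an edge condition and $\cO(1)$ look-up conditions of size at most $\log^5N$.

\subsection{Estimating an inner product}

We first show how to learn the inner product of a vector $x$ held by $u$ with a secret vector $c$. The two may be strongly correlated, so $c$ cannot be given to an edge at $u$. We will instead write $c$ as a very sparse vector minus six vectors, each of which on its own is independent of $x$.

\begin{lemma}\label{lem:estimate}
Let $s^2\le d\le N^2$, let $x\colon Z_u\to\{-M,\dots,M\}^d$, and let $c$ be a shared string, read as a vector in $\{\pm1\}^d$. The set of all labellings has a cheap extension which is the intersection of a routine condition and a circuit condition of size $\cO(d)$, and which has the following property. There is a shared string $\alpha$, encoding an integer with $\cO(\log N)$ bits, such that every labelling in the extension fixes $c$ and $\alpha$ and satisfies
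\[
\abs{\ip{x(z_a)}{c}-\alpha}\le12\,ds^{-1/4}\qquad\text{for all }a\in V_u.
\]
\end{lemma}

\begin{proof}
Pad $x$ with zeros and $c$ with ones so that $d$ becomes a power of two. This at most doubles $d$, so it suffices to prove the bound with $6$ in place of $12$.

A \defn{node} is a dyadic subinterval of $\{1,\dots,d\}$ of length at most $d/s$. The $s$ longest nodes are \defn{roots}, the singletons are \defn{leaves}, and the other nodes are \defn{internal}. Each non-leaf $I$ has two halves $I_0$ and $I_1$. A \defn{mark in $I$} is a vector $\pm e_i$ with $i\in I$, which we encode by $1+\log_2\abs I$ bits.

Fix a tuple. Choose a mark $\theta_I$ for every non-root $I$ and a mark $\theta'_I$ for every non-leaf $I$, independently, each of the form $c_ie_i$ with $i$ uniform in $I$. In particular, $\theta_{\{i\}}=c_ie_i$. We distribute marks among the six edges at $u$ as follows, with all random orders independent.
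\begin{itemize}
\item For every internal node $I$, the marks $\theta_I$ and $-\theta'_I$ go in a uniformly random order to the edges $u(u+1)$ and $u(u+2)$. They have \defn{multiplier} $\abs I$.
\item For every non-leaf $I$, the marks $\theta'_I$, $\theta'_I$, $-\theta_{I_0}$, $-\theta_{I_1}$ go in a uniformly random order to the edges $u(u+3),\dots,u(u+6)$. They have multiplier $\abs I/2$.
\end{itemize}
The edges $u(u+1)$ and $u(u+2)$ also both receive, as their key, the list of positions of the marks $\theta'_I$ over the roots $I$.

\begin{claim}
Each of the six edge strings is uniformly distributed.
\end{claim}

\begin{proof}
The mark that a given edge receives for $I$ is equally likely to be $c_ie_i$ or $-c_ie_i$, and in either case $i$ is uniform in $I$. It is therefore a uniformly random mark in $I$. The marks that this edge receives for different nodes, and its key if it has one, are functions of disjoint sets of independent variables.
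\end{proof}

Let $X_j$ be the sum, with multipliers, of the marks on the edge $u(u+j)$. The terms belonging to internal nodes cancel, which leaves
\begin{equation}\label{eq:telescope}
X_1+\dots+X_6=\frac ds\sum_{I\text{ root}}\theta'_I-c.
\end{equation}
The secret consists of the marks $\theta_I$ and $\theta'_I$ for non-leaves, the list $\xi$ of the entries of $x$ at the positions in the key, and the integer $\alpha=(d/s)\sum_{I\text{ root}}\ip x{\theta'_I}$. Having added these variables by Lemma~\ref{lem:variables}, we impose three conditions.
\begin{itemize}
\item The edge $u(u+j)$ checks that $\abs{\ip x{X_j}}\le ds^{-1/4}$.
\item A look-up at $u$ checks that $\xi$ lists the entries of $x$ at the positions in the key. Its size is $\cO(s\log N)\le\log^5N$.
\item A circuit reads $c$, the edge strings, and the secret. It checks for every node that the marks on the edges are the prescribed ones in some order, that the keys are as prescribed, and that $\alpha$ is the correct signed sum of $\xi$. It does not compare the signs of non-leaf marks with $c$. Its size is $\sum_I\cO(1+\log\abs I)+\cO(s\log N)=\cO(d)$.
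\end{itemize}
Our random choice always satisfies the last two conditions. By the claim, $\ip x{X_j}$ has mean zero and variance at most $M^2\sum_I\abs I^2\le2M^2d^2/s$. By Chebyshev's inequality, the first condition fails with probability at most $12M^2s^{-1/2}=o(1/\log N)$. So the extension is cheap.

Now take any labelling that satisfies the three conditions. All the strings read by the circuit are fixed, and they satisfy \eqref{eq:telescope}, since this identity does not depend on the signs of non-leaf marks. Every $a\in V_u$ has a neighbour of each other colour, so all six inequalities hold for $x(z_a)$. The look-up shows that $\alpha=(d/s)\sum_{I\text{ root}}\ip{x(z_a)}{\theta'_I}$. Taking the inner product of \eqref{eq:telescope} with $x(z_a)$ completes the proof.
\end{proof}

\subsection{Checking a linear equation}

We identify $\bZ_M^d$ with the integer vectors whose entries lie in $(-M/2,M/2)$. Two such vectors are \defn{nearly orthogonal} if their inner product has absolute value at most $d^{2/3}$. As $M$ is odd, Chebyshev's inequality shows that for $d\ge s^2$:
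\begin{equation}\label{eq:orth}
\text{a uniform vector is nearly orthogonal to a given one with probability }1-o(1/\log N).
\end{equation}
The next lemma checks an equation between vectors of $d\log_2M$ bits, using a circuit whose size does not involve the factor $\log M$.

\begin{lemma}\label{lem:zerosum}
Let $s^2\le d\le N^2$ and let $x_v\colon Z_v\to\bZ_M^d$ for each colour $v$. Let $R$ be the set of tuples for which the seven vectors are pairwise nearly orthogonal and sum to zero modulo $M$. Then $R$ has a cheap extension which is the intersection of a routine condition and a circuit condition of size $\cO(d)$, and which has the following property. In any labelling in the extension, if $a_v\in V_v$ are such that the vectors $x_v(z_{a_v})$ are pairwise nearly orthogonal, then their sum is zero modulo $M$ in all but $o(d)$ coordinates.
\end{lemma}

\begin{proof}
For a tuple in $R$ we have $\sum_vx_v=Mc$ over the integers, where $c\in\{-3,\dots,3\}^d$. Write $2c=c^1+\dots+c^6$ with $c^l\in\{\pm1\}^d$, and add the $c^l$ as a secret. Apply Lemma~\ref{lem:estimate} to each of the $42$ pairs $(x_v,c^l)$, obtaining estimates $\alpha_{v,l}$.

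Put $\gamma=42d^{-1/3}+504Ms^{-1/4}=o(1)$. We add a circuit which reads the $c^l$, the $\alpha_{v,l}$, and the local strings $\abs{x_v}^2$. It forms the integer vector $c=\frac12\sum_lc^l$ and checks that
\[
\Phi:=\sum_v\abs{x_v}^2-M\sum_{v,l}\alpha_{v,l}+M^2\abs c^2\le\gamma d.
\]
A binary tree of adders computes $\abs c^2$ with $\cO(d)$ gates. The rest of the computation takes $\cO(\log^2N)$ gates.

Consider a labelling that satisfies the conditions from Lemma~\ref{lem:estimate} and fixes the strings $\abs{x_v}^2$. If the vectors $x_v(z_{a_v})$ are pairwise nearly orthogonal, then expanding the square gives
\[
\Bigl\lvert\,\Bigl\lvert\sum_vx_v(z_{a_v})-Mc\Bigr\rvert^2-\Phi\Bigr\rvert\le\gamma d.
\]
For a tuple in $R$ with its secret chosen as above, the square is zero and so the check is passed. Conversely, if the check is passed, then $\sum_vx_v(z_{a_v})-Mc$ is an integer vector of squared norm at most $2\gamma d$. It thus has at most $2\gamma d$ non-zero entries.
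\end{proof}

\subsection{Constancy conditions}

Here the connectivity of $H$ is used. Two vectors that are constant on their classes will force four others to be constant as well.

\begin{lemma}\label{lem:constancy}
Let $s^3\le n\le DN$. Every constancy condition of size $n$ reduces cheaply to the intersection of a routine condition, a constancy condition of size $2n/3$, and a circuit condition of size $\cO(n/k)$.
\end{lemma}

\begin{proof}
We treat the colours one at a time. Suppose that the strings at $u$ have total length $n_u$, and let $d=\lceil n_u/(3.5\log_2M)\rceil+s^2$. A greedy choice gives a code in $\bZ_M^{4d}$ with minimum Hamming distance at least $d/4$ and at least $M^{4d}/(2^{4d}M^{d/4})\ge M^{3.5d}\ge2^{n_u}$ words. Encode the strings at $u$ as a codeword $(x_1,x_2,x_3,x_4)$, where each $x_j$ is a function $Z_u\to\bZ_M^d$.

Fix a tuple and choose $y,y'\in\bZ_M^d$ uniformly and independently. Give $y$ to the colour $u+1$ and $y'$ to the colour $u+2$. For $j=1,\dots,4$, give
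\[
w_j=-x_j-y-jy'
\]
to the colour $u+2+j$. Since $2$ and $3$ are invertible modulo $M$, any two of these six variables are independent and uniform, so the measure is flat.

For each $j$, the vectors $x_j,y,jy',w_j\in\bZ_M^d$ are held by four different colours and sum to zero. Impose the edge condition that any two of them are nearly orthogonal. By \eqref{eq:orth}, this holds with probability $1-o(1/\log N)$. Apply Lemma~\ref{lem:zerosum} to these vectors for each $j$, with the zero vector at the other three colours. Finally, impose the constancy condition that $y$ and $y'$ are fixed.

Take a labelling that satisfies all these conditions, and an edge $ab$ with $a\in V_u$ and $b\in V_{u+2+j}$. Both $a$ and $b$ have neighbours in $V_{u+1}$ and in $V_{u+2}$, and there is an edge between these two classes. As $y$ and $y'$ are fixed, the vectors $x_j(a)$, $y$, $jy'$, $w_j(b)$ are pairwise nearly orthogonal. By Lemma~\ref{lem:zerosum},
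\[
x_j(a)+w_j(b)=-y-jy'
\]
in all but $o(d)$ coordinates. So the vectors $x_j$ at two vertices of $V_u$ with a common neighbour in $V_{u+2+j}$ differ in $o(d)$ coordinates. Since $V_u\cup V_{u+2+j}$ induces a connected graph on at most $h$ vertices, the same holds for any two vertices of $V_u$. Their codewords therefore differ in fewer than $d/4$ coordinates, and so are equal. Thus the strings at $u$ are fixed, and we have a reduction.

The new constancy condition has size $2\lceil d\log_2M\rceil\le4n_u/7+o(n)$, and the circuit has size $\cO(d)=\cO(n/k)$. Summing over $u$ proves the lemma.
\end{proof}

\subsection{Circuit conditions}

To apply Lemma~\ref{lem:zerosum} to a circuit, we express the circuit by linear equations and pack $k$ of them into each coordinate of $\bZ_M^d$.

\begin{lemma}\label{lem:circuit}
Let $s^3\le m\le N$. Every circuit condition of size $m$ reduces cheaply to the intersection of a routine condition, a constancy condition of size $\cO(m\log k)$, and a circuit condition of size $\cO(m/k)$.
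\end{lemma}

\begin{proof}
Add the values of all the gates as a secret, so that each is a sum of three local bits. That every gate is evaluated correctly and the output is $1$ is a conjunction of at most $m+1$ \defn{clauses}, each involving at most nine local bits. Distribute the clauses as evenly as possible among the primes $q_1,\dots,q_k$.

Consider a clause with bits $b_1,\dots,b_r$ that is assigned to the prime $q$. For every non-empty $S\subset\{1,\dots,r\}$, choose a uniformly random polynomial $f_S$ of degree at most $2$ over $\bF_q$ with $f_S(0)=\prod_{i\in S}b_i$. Give $f_S(v)$ to the colour $v$. As $q>7$, any two of these seven values are independent and uniform. Making all choices independently, we obtain a flat probability measure. Let $P$ be the multilinear polynomial that is $0$ on assignments satisfying the clause and $1$ on the others. The new variables satisfy the following equations.
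\begin{itemize}
\item For each $S$, the seven values $f_S(v)$ lie on a polynomial $f_S$ of degree at most $2$.
\item For each $i$, we have $f_{\{i\}}(0)=b_i$.
\item For each $S$ and $i\notin S$, we have $f_{S\cup\{i\}}(0)=(f_Sf_{\{i\}})(0)$.
\item $P$ vanishes when each monomial $\prod_{i\in S}b_i$ is replaced by $f_S(0)$.
\end{itemize}
Conversely, these equations imply that the clause holds. The value at $0$ of a polynomial of degree at most $4$ is a fixed linear combination of its values at $1,\dots,7$. So the list above amounts to $\cO(1)$ equations over $\bF_q$, each of the form $g_1+\dots+g_7=0$ with $g_v$ a function of the data at $v$.

Collecting these, we have one such equation in $\bF_{q_i}^{d'}$ for each $i$, where we may take $d'=\Theta(m/k)$. Let $d=4d'\ge s^2$. There is a linear map $\bF_{q_i}^{d'}\to\bF_{q_i}^d$ under which every non-zero vector has an image with at least $d/4$ non-zero entries, since a random map fails with probability at most $q_i^{d/4}\cdot2^dq_i^{-3d/4}<1$. Apply these maps, and combine the primes by the Chinese remainder theorem. We obtain vectors $y_v\in\bZ_M^d$, with $y_v$ a function of the data at $v$, such that for every tuple:
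\begin{equation}\label{eq:gap}
\sum_vy_v\text{ is zero if all the equations hold, and has at least $d/4$ non-zero entries if not.}
\end{equation}

Next add vertex variables $r_v\in\bZ_M^d$, chosen uniformly subject to $\sum_vr_v=0$. This measure is flat. Each of the two lists $(r_v)$ and $(r_v+y_v)$ sums to zero and consists of pairwise independent uniform vectors. Impose the edge condition that the vectors in each list are pairwise nearly orthogonal, which is cheap by \eqref{eq:orth}. Apply Lemma~\ref{lem:zerosum} to both lists. Finally, impose the constancy condition that the inputs of the original circuit and all fourteen vectors are fixed. Its size is $m+\cO(d\log M)=\cO(m\log k)$.

Take a labelling that satisfies these conditions, and choose any vertex of each colour. The vectors are fixed and there is an edge between any two classes, so the vectors in each list are pairwise nearly orthogonal. By Lemma~\ref{lem:zerosum}, both $\sum_vr_v$ and $\sum_v(r_v+y_v)$ have $o(d)$ non-zero entries. By \eqref{eq:gap}, all the equations hold at the chosen vertices, and hence so do all the clauses. The original circuit therefore accepts its inputs, which are fixed.
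\end{proof}

\section{Building the tower}\label{sec:tower}

So far we have lost almost no weight, but we have accumulated look-ups. We now remove these at a cost that does not depend on their size.

\begin{lemma}\label{lem:lookup}
Every look-up condition of size $n$ reduces with weight $e^{-2}$ to the intersection of an edge condition and a circuit condition of size $\cO(n^3)$.
\end{lemma}

\begin{proof}
Let the look-up be at $u$. After padding, we may read $\xi$ and the values of $T$ as vectors in $\{\pm1\}^n$. Let $L$ be a power of two with $2n<L\le4n$. An \defn{entry} is a pair $(A,b)\in\bZ_L^n\times\bZ_L$, and it is \defn{correct for} a vector $\tau$ if $\ip\tau A=b$.

Fix a tuple that satisfies the look-up. Choose $A_1\in\bZ_L^n$ uniformly, and put $A_2=A_1+\xi$ and $b_i=\ip\xi{A_i}$. For $i=1,2$, let the $i$th \defn{short list} consist of $L-1$ independent uniform entries. Form the $i$th \defn{long list} from it by inserting $(A_i,b_i)$ at a uniformly random one of the $L$ places. The edge $u(u+i)$ receives long list $i$ and short list $3-i$. The two inserted entries and their places are secret.

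Restrict to the event that no entry of either short list is correct for $\xi$. This has probability $(1-1/L)^{2(L-1)}\ge e^{-2}$. A long list then has exactly one correct entry, and any particular list of this kind arises with probability at most
\[
L^{-1}\cdot L^{-n}\cdot L^{-(n+1)(L-1)}=L^{-(n+1)L},
\]
which is its uniform probability. Before the restriction, short list $3-i$ is uniform and independent of long list $i$. So Lemma~\ref{lem:variables} applies.

The edge $u(u+i)$ computes $\tau=T(z_a,\kappa_i)$, where $a$ is its end of colour $u$. It checks that its long list has an entry that is correct for $\tau$, and that its short list has none. A circuit reads $\kappa_1$, $\kappa_2$, $\xi$, and the new strings. It checks that $\kappa_1=\kappa_2$, that each long list is obtained from the corresponding short list by the stated insertion, and that $A_2=A_1+\xi$ and $b_2=b_1+n$. Its size is $\cO(Ln\log L)=\cO(n^3)$. Our random choice passes all these checks.

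Take any labelling that passes them, and let $a\in V_u$. Then $a$ has neighbours in $V_{u+1}$ and $V_{u+2}$, and the two edges compute the same vector $\tau$. Long list $i$ has a correct entry and short list $i$ does not, so $(A_i,b_i)$ is correct for $\tau$ for both values of $i$. Subtracting gives $\ip\tau\xi\equiv n\pmod L$. As $L>2n$, we have $\ip\tau\xi=n$, and so $\tau=\xi$.
\end{proof}

\begin{proposition}\label{prop:phase}
If $N$ is sufficiently large in terms of $h$, then every circuit condition of size $N$ reduces with weight $e^{-15}$ to the intersection of an edge condition and a circuit condition of size $\log^{20}N$.
\end{proposition}

\begin{proof}
Say that a condition has \defn{order $m$} if it is the intersection of a constancy condition of size $Dm$ and a circuit condition of size $m$. If $s^3\le m\le N$, apply Lemma~\ref{lem:constancy} to the first and Lemma~\ref{lem:circuit} to the second. As $k=D^2$, we reduce cheaply to the intersection of a routine condition, a constancy condition of size $2Dm/3+\cO(m\log D)$, and a circuit condition of size $\cO(m/D)$. The implied constants are absolute. We may therefore choose $D$ so that the last two conditions together have order $3m/4$.

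Start from $m=N$ and repeat this step, with $N$ and $s$ unchanged. After $\cO(\log N)$ steps, of total weight $1-o(1)$, the order is less than $s^3$. We are then left with an edge condition, a circuit condition of size $\cO(Ds^3)$, and $\cO(\log N)$ look-ups of size at most $\log^5N$. Merge the look-ups at each colour into one of size $\cO(\log^6N)$, and apply Lemma~\ref{lem:lookup} seven times. The total weight is at least $(1-o(1))e^{-14}$, and the final circuit has size $\cO(\log^{18}N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seven}]
Let $N_0=N_0(h)$ be an integer so large that Proposition~\ref{prop:phase} applies to all $N\ge N_0$, and that at most two applications of it take the size from $N$ to at most $\max\{\log_2N,N_0\}$.

A circuit condition of size $N_0$ reduces to an edge condition with weight $4^{-N_0}$. Indeed, give every colour a copy of the entire input to the circuit, padded to $N_0$ bits, and put mass $4^{-N_0}$ on this single outcome. Each edge checks that its ends have the same copy, that the circuit accepts it, and that it agrees with the local strings at both ends. This is a reduction because linked graphs are connected.

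Now let $N=\tow(j)$, let $Z_1=Z_2=Z_3=\{0,1\}^N$, and let the other $Z_v$ be singletons. Let $R$ be the condition that the data at the colours $1$, $2$, and $3$ are fixed and sum to zero modulo $2$. It is a circuit condition of size $3N\le\tow(j+2)$. By at most $2j+4$ applications of Proposition~\ref{prop:phase} and the preceding paragraph, $R$ reduces to an edge condition $R'$, on data $Z_v\times\Omega_v$, with weight
\[
p\ge e^{-15(2j+4)}4^{-N_0}\ge e^{-Cj},
\]
where $C$ depends only on $h$.

Let $G$ be the $7$-partite graph with parts $Z_v\times\Omega_v$ whose edges are the pairs allowed by $R'$. The uniform probability measure on the tuples of $R$ is flat. Following it with the measures given by the reduction yields a flat measure of mass at least $p$ on copies of $K_7$ in $G$. So $G$ has weight $e^{-Cj}$.

Finally, a colour-preserving homomorphism to $G$ from a linked graph on at most $h$ vertices is a labelling in $R'$, and hence gives a labelling in $R$. Fix one vertex of each of the colours $1$, $2$, and $3$. The strings in $\{0,1\}^N$ at these vertices must sum to zero, which happens for a proportion $2^{-N}\le1/\tow(j)$ of all colour-preserving maps.
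\end{proof}

\section{Open questions}

Our methods do not apply to three colours, and they do not bear on Ruzsa's question. With three colours, a vector that the chain reaction makes constant on one class can already be computed by the edges between the other two, so the reaction stops after one step.

\begin{question}
Is any uniquely $3$-colourable graph $K_3$-abundant?
\end{question}

Seven colours are needed above because Lemma~\ref{lem:estimate} uses six edges at each colour. We do not expect this number to be optimal.

\begin{question}
Does Theorem~\ref{thm:tower} hold for $t\in\{4,5,6\}$?
\end{question}

Finally, a gap remains between the two sides of the classification problem. The splittable graphs of \cite[Section~2]{GHIM}, in which every subgraph has an edge cut using only two colours, are abundant. The linked graphs treated here remain connected when all but two colours are deleted. A natural first step into the gap is the following.

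\begin{question}
Suppose that in every $t$-colouring of $H$, each vertex has a neighbour of every other colour, and deleting any two colour classes leaves a connected graph. If $t$ is large, must $1/\delta_{K_t,H}(\eps)$ be a tower of height $\Theta(\log(1/\eps))$?
\end{question}

\end{document}
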